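# Unique continuation fails under a lower Ricci curvature bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge4$ we construct non-collapsed Ricci limit spaces carrying nonzero harmonic functions and Laplace eigenfunctions that vanish on an open set. All tangent cones of these spaces are Euclidean. The metric can be uniformly close to the round metric on $S^n$, with an eigenfunction supported in a thin tube about a great circle. This gives a negative answer to the weak unique continuation problem for RCD spaces. It also shows that on smooth manifolds there is no three-ball inequality, and no Donnelly–Fefferman growth bound, controlled by a lower Ricci bound, volume and diameter.

## 1. Introduction

### Known results

Donnelly and Fefferman [DF] proved that a $\lambda$-eigenfunction on a closed smooth manifold satisfies
$$\max_{B(x,3s)}|u|\le Ce^{C\sqrt\lambda}\max_{B(x,2s)}|u|.$$
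This is a quantitative form of unique continuation. It follows from the almost monotonicity of the frequency of harmonic functions, due to Garofalo and Lin [GL]. Mangoubi [M] proved that monotonicity with constants depending only on two-sided bounds for the sectional curvature. He asked whether one of these bounds can be relaxed to a Ricci bound [M, §7.3]. If just one is relaxed, the sectional curvature is still bounded on both sides. The substantial form of the question is whether a lower Ricci bound suffices.

The qualitative version is a well-known problem: *can a nonzero harmonic function or eigenfunction on a connected $\mathrm{RCD}(K,N)$ space vanish on a ball?* See [DZ1] and [V, Open question 4.14]. The best previous results are these.

* Deng and Zhao [DZ1] proved that it cannot when $N=2$, or on non-collapsed limits with two-sided Ricci bounds.
* Honda and Lu [HL] proved unique continuation for the wave equation, and hence for eigenfunctions, on RCD spaces whose regular set has a Lipschitz Riemannian structure.
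* For $N\ge4$, Deng and Zhao [DZ1, DZ2] found harmonic functions and eigenfunctions vanishing to infinite order at one point, the singular tip of a collapsed horn. They asked whether this can happen at a regular point.

Without curvature assumptions, unique continuation holds for Lipschitz coefficients [AKS] and fails for Hölder coefficients [P, Mi, F].

### New results

Call a continuous Riemannian metric $g$ on a closed $n$-manifold a **$K$-limit** if it is a uniform limit of smooth metrics with $\mathrm{Ric}\ge K$. Then $(M,d_g,\mathrm{vol}_g)$ is a non-collapsed Ricci limit space, and hence an $\mathrm{RCD}(K,n)$ space [GMS]. Since $g$ is continuous, every tangent cone is $\mathbb R^n$, and the Laplacian $\Delta_g$ is that of the Dirichlet form $\int|du|_g^2\,d\mathrm{vol}_g$.

**Theorem A.** *Let $(M,g_0)$ be a closed smooth manifold of dimension $n\ge4$ with $\mathrm{Ric}(g_0)>K$. Let $\Omega\subset M$ be a smooth domain with nonempty boundary, and let $\delta>0$. There are a $K$-limit $g$ with $|g-g_0|<\delta$, an open set $U\supset\overline\Omega$, and $u\in C^\infty(U)$ such that $\Delta_gu=0$ and the interior of $\{u=0\}$ is exactly $\Omega$. The metric $g$ is smooth off $\partial\Omega$ and equals $g_0$ on $\Omega$.*

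**Theorem B.** *Let $g_0$ be the round metric on $S^n$, $n\ge4$. Let $K<n-1$, $\delta>0$ and $0<\vartheta<\pi/2$. For every sufficiently large integer $k$ there are a $K$-limit $g$ with $|g-g_0|<\delta$ and a nonzero $u\in C^\infty(S^n)$ such that*
$$\Delta_gu+k(k+n-1)u=0$$
*and $u$ vanishes outside the $\vartheta$-neighbourhood of a great circle.*

By scaling, weak unique continuation fails in $\mathrm{RCD}(K,N)$ for every $K\in\mathbb R$ and $N\ge4$. The functions $e^{-\lambda s}u$ and $\cos(\sqrt\lambda s)u$ show that it also fails for the heat and wave equations. On smooth manifolds we obtain the following.

**Corollary C.** *Let $n\ge4$ and $\delta>0$. For each statement below there are smooth metrics $g_j$ on $S^n$, with $\mathrm{Ric}(g_j)\ge n-1$ and uniformly $\delta$-close to the round metric, and a fixed point $x$ and radius $s>0$, for which it holds.*

1. *There are eigenfunctions $u_j$ of $g_j$, with bounded eigenvalues, such that $\max_{B(x,3s)}|u_j|\big/\max_{B(x,2s)}|u_j|\to\infty$.*
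2. *There are $g_j$-harmonic functions $u_j$ on $B(x,4s)$ with $|u_j|\le1$, $\inf_j\max_{B(x,2s)}|u_j|>0$ and $\max_{B(x,s)}|u_j|\to0$.*

We do not settle the case $n=3$, or the case of Alexandrov spaces.

### Method

Let $t$ be the distance to $\Omega$. We first construct a metric and a function $T\approx t$ with the following property. At each point there is one unit vector $\xi$ orthogonal to $\nu=\nabla T/|\nabla T|$ such that
$$\mathrm{Hess}\,T(\nu,\nu)+\mathrm{Hess}\,T(\xi,\xi)\ge 3t^{-2}.$$
The main new point, Lemma 1, is that any amount of such convexity can be created with an arbitrarily small loss in the lower Ricci bound. Corrugating $T$ creates it outside thin tubes of codimension two. A shear of the metric creates it inside the tubes. The negative Ricci curvature of the shear is then cancelled by adding positive curvature in two stages.

This convexity yields local approximate solutions lying under an envelope that vanishes to infinite order on $\partial\Omega$. We superpose them and remove the error by a $C^2$-small change of metric.

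The local solutions are Hörmander's complex-phase waves [H, Chs. VI, VIII]. Absorbing an error into the coefficients is the classical route to non-uniqueness [P, AB]. To my understanding, random superpositions of local waves followed by a correction of the coefficients also appear in the recent counterexamples to Yau's nodal conjecture [O]. Apart from standard elliptic theory, everything needed is proved below.

## 2. Creating convexity while keeping the Ricci bound

**Lemma 1.** *For $n\ge4$ there are $\eta>0$ and $P_0$ with the following property. Let $P\ge P_0$. Let $g_0$ be a smooth metric on an open subset of $\mathbb R^n$ with coordinates $x_0,\dots,x_{n-1}$, and let $\chi\ge0$ be smooth and compactly supported there. Assume*
$$|g_0-I|\le\eta,\qquad g_0^{0j}=0\ \ (j\ge1),\qquad \|g_0\|_{C^3}+\|\chi\|_{C^3}\le P.$$
*Then there are a smooth symmetric tensor $p$ and a smooth function $v$, supported in $\operatorname{supp}\chi$, such that $g=g_0+p$ and $T=x_0+v$ satisfy:*

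* **(a)** $|p|+|v|+|dv|\le1/P$.
* **(b)** $\mathrm{Ric}(g)\ge\mathrm{Ric}(g_0)-g_0/P$.
* **(c)** *Put $D=\mathrm{Hess}_gT-\mathrm{Hess}_{g_0}x_0$ and $\nu=\nabla^gT/|\nabla^gT|$. At each point there is a $g$-unit vector $\xi\perp\nu$ with*
$$D(\nu,\nu)+\omega D(\xi,\xi)\ge\tfrac14\chi^2-\omega\qquad\text{for all }\omega\ge1.$$
* **(d)** *The $C^l$ norms of $p,v$ are bounded by a polynomial, depending only on $l$ and $n$, in $P$ and the $C^{l+1}$ norms of $g_0,\chi$.*

*Proof.* The notation introduced in this proof is local to it. Constants $C$, and those in $O(\cdot)$ and $\lesssim$, depend only on $n$. We write $O^*(s)$ for a quantity bounded by $CP^Cs$. Put $\varepsilon=P^{-Q}$. The exponent $Q=Q(n)$ is chosen last, so that each of the finitely many terms $O^*(\varepsilon)$ below is at most $P^{-2}$. Set
$$R=\varepsilon^6,\qquad r=\varepsilon^{12},\qquad\rho=\varepsilon^{34},\qquad m=\varepsilon^{-5},\qquad a=\tfrac1{22}.$$

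**Step 1: profiles.** Fix an even cutoff $0\le\kappa\le1$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Put
$$d=\operatorname{dist}(x_1,R\mathbb Z),\quad \zeta=\kappa(d/r),\quad d'(s)=\operatorname{dist}(s,\pi r\mathbb Z),\quad \sigma_1(s)^2=\rho^2+r^2\sin^2(s/r).$$
Define $R$-periodic functions $V(x_1)$, $f(x_1)$ and a $\pi r$-periodic function $Y(s)$, all of mean zero, by
$$
\begin{aligned}
V''&=1+\varepsilon^{-6}\kappa(d/2r)-c_1\varepsilon^{-6}\kappa(2d/r),\\
Y''&=2(r/\sigma_1)^{1-a}-c_2\varepsilon^{-22}\kappa(2d'/\rho),\\
f''&=m\,\kappa(d/2r)-c_3\varepsilon .
\end{aligned}
$$
The $c_i$ are chosen to give the right sides mean zero. They are $O(1)$; for $c_2$, note that $(r/\sigma_1)^{1-a}$ has integral $O(r)$ over a period. Hence
$$
\begin{gathered}
|V|\lesssim R^2,\quad |V'|\lesssim R,\quad |V''|\lesssim\varepsilon^{-6},\\
|Y|\lesssim r^2,\quad |Y'|\lesssim r,\quad |Y''|\lesssim\varepsilon^{-22},\qquad
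|f|\lesssim\varepsilon^{13},\quad |f'|\lesssim\varepsilon^7 .
\end{gathered}\tag{1}
$$

For $y=(y_2,y_3)$ put
$$\sigma^2=\rho^2+r^2\sin^2(y_2/r)+r^2\sin^2(y_3/r),\qquad F=mr^{2-a}\sigma^a,\qquad W=F/\sigma^2 .$$
Then
$$\sigma^2W\lesssim mr^2=\varepsilon^{19},\qquad \sigma W=\varepsilon^7(r/\sigma)^{1-a}\le\varepsilon^{-14}.\tag{2}$$
We have $|\partial\sigma|\le1$ and $\partial^2(\sigma^2)=2I+O(\sigma^2/r^2)$. Thus
$$\partial^2F=aW\big(I-(2-a)\,\partial\sigma\otimes\partial\sigma\big)+O(m),$$
and so
$$\Delta_yF\ge a^2W-Cm,\qquad\partial^2F\ge-(aW+Cm)I.\tag{3}$$

Let $b(y)$ be the $\pi r$-periodic extension, in both variables, of $-\varepsilon^{-14}y_2\,\kappa(y_2/\rho)\kappa(y_3/\rho)$. On its support $\sigma\asymp\rho$ and $W\asymp\varepsilon^{-48}$. Therefore
$$|\partial^lb|+|\partial^lF|\lesssim\sigma^{2-l}W\qquad(l=0,1,2).\tag{4}$$

**Step 2: the perturbation.** On each *sheet* $\{|x_1-x_1^*|<2r\}$, $x_1^*\in R\mathbb Z$, replace $x_2,x_3$ by
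$$y_j=x_j-(x_1-x_1^*)\,g_0^{1j}/g_0^{11}\qquad(j=2,3).$$
This gives local coordinates near every point of the sheet. In them $g_0=I+O(\eta)$, the derivatives of $g_0$ and $\chi$ up to order two are $O^*(1)$, and
$$g_0^{01}=0,\qquad g_0^{0j},\,g_0^{1j}=O^*(r)\quad(j=2,3).\tag{5}$$
We compute in these coordinates on the sheets and in the original ones elsewhere.

Put
$$E=\sum_{i\ne2,3}dx_i^2+B(dy_2^2+dy_3^2),\qquad B=1+\frac{n-2}{a},$$
$$H=A\,b\,(dx_0\otimes dx_1+dx_1\otimes dx_0)-C_1FE,$$
and define
$$p=\chi^2(\zeta^2H-C_2fg_0),\qquad v=\chi^2\tilde v,\qquad\tilde v=V(x_1)+\zeta^2\big(Y(y_2)+Y(y_3)\big).$$
These are smooth, because $\zeta$ is supported in the sheets. The constants $A,C_1,\eta,C_2$ are chosen in that order and depend only on $n$. The value of $A$, given in Step 4, depends only on the constants in (1).

We have $p=O^*(\varepsilon^{13})$, $v=O^*(r)$ and $dv=O^*(R)$, which gives (a). Property (d) is clear from the formulas.

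**Step 3: Ricci curvature.** Let
$$L(p)_{ij}=\tfrac12\sum_k\big(\partial_k\partial_ip_{kj}+\partial_k\partial_jp_{ki}-\partial_k^2p_{ij}-\partial_i\partial_jp_{kk}\big)$$
be the Euclidean linearization of Ric. The coordinate formula for Ric gives
$$\mathrm{Ric}(g)-\mathrm{Ric}(g_0)\ge L(p)-C_n\eta|\partial^2p|\,I-O^*\big(|p|+|\partial p|+|\partial p|^2\big)I.\tag{6}$$

The matrix $L(-FE)$ is block diagonal. It equals $\frac12\big(B\Delta_yF\,I+(n-2)\partial^2F\big)$ on the $y$-plane and $\frac12\Delta_yF\,I$ in the other directions. By (3), $L(-FE)\ge(\frac12a^2W-Cm)I$. By (4) we can fix $C_1$ so that
$$L(H)\ge(4W-Cm)I.$$

The terms of $\partial^2(\zeta^2H)$ in which $\zeta$ is differentiated are $O(\zeta\sigma W/r+m)$. For any $\theta>0$, (2) gives $\zeta\sigma W/r\le\theta\zeta^2W+Cm/\theta$. Hence
$$L(\zeta^2H)\ge(3\zeta^2W-Cm)I,\qquad|\partial^2(\zeta^2H)|\lesssim\zeta^2W+m.$$
For $\eta$ small it follows that
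$$L(\zeta^2H)-C_n\eta|\partial^2(\zeta^2H)|\,I\ge\big(2\zeta^2W-Cm\,1_{\{d\le2r\}}\big)I.\tag{7}$$

Next, $L(-fI)=\frac12f''\big(I+(n-2)dx_1^2\big)$. Since $g_0=I+O(\eta)$, the terms involving $f''$ contribute at least
$$C_2\chi^2\big(\tfrac14m\,1_{\{d\le2r\}}-C\varepsilon\big)I$$
to (6). Fix $C_2$ so that this cancels $\chi^2$ times the negative term in (7).

The remaining terms in (6) are those where a derivative falls on $\chi$ or $g_0$, and the lower order terms. They are
$$O^*\big(\chi\zeta\sigma W+\chi^2\zeta^2\sigma^2W^2+\varepsilon^7\big)=O^*(\varepsilon)\,(\chi^2\zeta^2W+1).$$
Here we used (2) and $\chi\zeta\sigma W\le\varepsilon\chi^2\zeta^2W+\sigma^2W/\varepsilon$. Therefore $\mathrm{Ric}(g)-\mathrm{Ric}(g_0)\ge(\chi^2\zeta^2W-O^*(\varepsilon))I$, proving (b).

**Step 4: the Hessian.** Let $Z=\nabla^gT$. For a bounded vector $X$, the formula for the difference of two Levi-Civita connections gives
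$$D(X,X)=\chi^2\,\partial^2\tilde v(X,X)-(\partial_Xp)(X,Z)+\tfrac12(\partial_Zp)(X,X)+O^*(\varepsilon).\tag{8}$$
Since $R^2=r$, we have $\partial_0T=1+O^*(r)$, $\partial_1T=O^*(R)$ and $\partial_jT=O^*(r)$ for $j\ge2$. So $Z^0\ge\frac12$ and $Z^1=O^*(R)$. On the sheets, (5) also gives $Z^2,Z^3=O^*(r)$.

Off the sheets $\tilde v=V$. On the sheets the only nonzero second derivatives of $\tilde v$ are
$$\tilde v_{11}=V''+O(1),\qquad \tilde v_{1j}=O(1),\qquad \tilde v_{jj}=\zeta^2Y''(y_j)\qquad(j=2,3).$$
By (1), $\partial^2\tilde v(Z,Z)=O^*(\varepsilon^2)$ everywhere. By (1), (2) and (4),
$$
\begin{gathered}
\partial_ip=O^*(\varepsilon^7)\quad (i\ne2,3),\qquad
\partial_jp=\chi^2\zeta^2\partial_jH+O^*(\varepsilon^7)\quad (j=2,3),\\
\partial_Zp=O^*(\varepsilon^{-2}\chi^2\zeta^2+\varepsilon^7).
\end{gathered}\tag{9}
$$

At each point we shall choose a vector $X'$ and a number $\Lambda\ge1$. Put $X=X'+X^0\partial_0$, where $X^0=O^*(R)$ is determined by $dT(X)=0$. We claim
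$$D(X,X)\ge\chi^2\Lambda-O^*(\varepsilon)(\chi^2\Lambda+1),\qquad D(Z,Z)=O^*(\varepsilon)(\chi^2\Lambda+1).\tag{10}$$

*Case 1: $d\ge2r$.* Take $X'=\partial_1$ and $\Lambda=1$. Here $V''\ge1$ and $\partial p=O^*(\varepsilon^7)$, so (8) gives (10).

*Case 2: $r\le d<2r$.* Take $X'=\partial_1$ and $\Lambda=\varepsilon^{-6}$. Here $V''\ge\Lambda$, so (8) and (9) give (10).

*Case 3: $d<r$, and $d'(y_j)\ge\rho$ for some $j\in\{2,3\}$.* Take $X'=\partial_j$ and $\Lambda=Y''(y_j)=2(r/\sigma_1(y_j))^{1-a}$. Since $\sigma\ge\sigma_1(y_j)$, (2) and (4) give $\partial p=O^*(\varepsilon^7)(\chi^2\Lambda+1)$. Again (10) follows.

*Case 4: $d<r$ and $d'(y_2),d'(y_3)<\rho$.* Take $X'=\partial_1+\varepsilon^8\partial_2$ and $\Lambda=\varepsilon^{-6}$. By (1),
$$\partial^2\tilde v(X,X)=V''+\varepsilon^{16}Y''(y_2)\ge-C_3\Lambda.$$
Here $\partial_2b=-\varepsilon^{-14}$, $\partial_2F=O(\varepsilon^{-14})$ and $E(X,Z)=O^*(R)$. Hence
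$$-(\partial_Xp)(X,Z)=\chi^2\big(A\Lambda Z^0+O^*(1)\big)+O^*(\varepsilon^7).$$
With $A=2(C_3+1)$, (8) and (9) give (10).

Finally, $|X|_g$ and $|Z|_g$ are $1+O(\eta)$. So $\xi=X/|X|_g$ satisfies $D(\xi,\xi)\ge\frac12\chi^2\Lambda-\frac12$, while $D(\nu,\nu)\ge-\frac14\chi^2\Lambda-\frac12$. This proves (c). ∎

## 3. The metric and the envelope

We prove Theorems A and B together, and call them cases A and B. In case B, let $\Omega$ be the set of points at distance greater than $\vartheta$ from the great circle.

Let $\Sigma=\partial\Omega$, and let $t$ be the signed $g_0$-distance to $\Sigma$, positive outside $\Omega$. Near $\Sigma$ we have $g_0=dt^2+\gamma_t$. Cover $\Sigma$ by finitely many charts which, together with $t$, give coordinates where $|g_0-I|\le\eta/2$ for small $t$. Call a tensor on $\{t>0\}$ **tame** if each of its derivatives in these coordinates is bounded by $Ct^{-C}$, with $C$ depending on the derivative.

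**Proposition 2.** *Let $\omega_0\ge1$. For each large integer $i_0$ put $t_*=i_0^{-1/2}$ and $t^*=(i_0-1)^{-1/2}$. There are a tame smooth metric $g_1$ and a tame smooth function $T$ on $\{0<t\le t^*\}$ with the following properties. The implied constants do not depend on $i_0$.*

1. *$g_1-g_0=\sum_{i\ge i_0}p_i$, where $p_i$ is smooth and compactly supported in $\{(i+1)^{-1/2}<t<i^{-1/2}\}$.*
2. *$g_1=g_0+O(t)$, $\ \mathrm{Ric}(g_1)\ge\mathrm{Ric}(g_0)-O(t)g_0$, $\ T=t+O(t^2)$ and $dT=dt+O(t)$.*
3. *$T$ depends only on $t$ where $t\ge t_*$.*
4. *With respect to $g_1$, at every point there is a unit vector $\xi\perp\nu=\nabla T/|\nabla T|$ such that*
$$\mathrm{Hess}\,T(\nu,\nu)+\omega\,\mathrm{Hess}\,T(\xi,\xi)\ge3t^{-2}\qquad(1\le\omega\le\omega_0).\tag{11}$$

*Proof.* Put $t_i=i^{-1/2}$ and $I_i=[t_{i+1},t_i]$, so $|I_i|\asymp t_i^3$. Choose smooth $\beta_\alpha\ge0$ on $\Sigma$, subordinate to the charts, with $\sum\beta_\alpha^2=1$. Choose functions $h_{i\alpha}(t)\ge0$ with pairwise disjoint supports inside $I_i$, each symmetric about the midpoint of $I_i$, such that
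$$\tfrac14\int h_{i\alpha}^2\,dt=\int_{I_i}4t^{-2}dt .$$
We take them to be rescalings of fixed smooth functions, so they are tame and $O(1/t)$. Put $\chi_{i\alpha}=\beta_\alpha h_{i\alpha}$ and $\chi^2=\sum_{i\ge i_0,\alpha}\chi_{i\alpha}^2$.

Define $c$ on $\Sigma\times(0,t^*]$ by
$$c_{tt}=4t^{-2}-\tfrac14\chi^2,\qquad c_t(\cdot,t_i)=0\ \ (i\ge i_0),\qquad c\to0\ \text{ as }t\to0.$$
This is consistent, since $c_{tt}$ has integral zero over each $I_i$ with $i\ge i_0$. We have $c_{tt}=O(t^{-2})$, $c_t=O(t)$ and $c=O(t^2)$, and the same bounds hold for all derivatives of these along $\Sigma$.

By symmetry, the first moment of $h_{i\alpha}^2$ does not depend on $\alpha$. So each $c(\cdot,t_i)$ is constant on $\Sigma$, and $c$ depends only on $t$ for $t\ge t_*$. The function $T_0=t+c$ satisfies
$$\mathrm{Hess}_{g_0}T_0=c_{tt}\,dt^2+O(1).\tag{12}$$

For each $(i,\alpha)$ we choose coordinates near $\operatorname{supp}\chi_{i\alpha}$. Let $x_0=T_0$. Extend the coordinates of the $\alpha$-th chart from $\{t=t_{i+1}\}$ so that they are constant along the gradient lines of $T_0$. Parametrized by $t$, these lines solve
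$$\dot x=\gamma_t^{-1}d_\Sigma c/(1+c_t).$$
The right side is tame, and is $O(t^2)$ together with all its derivatives along $\Sigma$. So the change of coordinates is $C^1$-close to the identity and tame, with tame inverse. In the new coordinates $g_0^{0j}=0$ for $j\ge1$, and $|g_0-I|\le\eta$.

Apply Lemma 1 to $\chi_{i\alpha}$ with $P=t_i^{-C}$, for a fixed large $C\ge2$. The resulting pairs $(p_{i\alpha},v_{i\alpha})$ have disjoint supports. Put $p_i=\sum_\alpha p_{i\alpha}$ and $T=T_0+\sum v_{i\alpha}$. Tameness and properties 1–3 follow.

For (11), take $\xi$ from Lemma 1, or any unit $\xi\perp\nu$ outside the supports. Then $dt(\nu)=1+O(t)$ and $dt(\xi)=O(t)$. By (12) and Lemma 1(c), the left side of (11) is at least
$$c_{tt}+\tfrac14\chi^2-O(t^{-1}+\omega_0)\ge3t^{-2}.\qquad∎$$

For a constant $\mu>0$ and a large parameter $k$, put
$$\tau=k\mu\,e^{1/T},\qquad\psi=k\Psi,\qquad\Psi=\mu\int^{T}e^{1/s}\,ds,$$
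so that $d\psi=\tau\,dT$. Our envelope is $e^\psi$. Fix levels $t_*<s_1<s_2<s_3<s_4<t^*$.

**Case A.** Take $\lambda=0$, $u_0=0$, $\omega_0=\mu=1$, and any constant of integration.

**Case B.** Take $\lambda=k(k+n-1)\le2k^2$. Let $u_0=\operatorname{Re}z^k$, where $z$ is the complex coordinate in the plane of the great circle. This is a $\lambda$-eigenfunction of $g_0$. With $\Psi_0=\log|z|=\log\cos(\vartheta-t)$, we have on $\{t_*\le t\le t^*\}$
$$|\partial^lu_0|\le C_lk^le^{k\Psi_0},\qquad|du_0|\ge ck\,e^{k\Psi_0}.\tag{13}$$
Take $\omega_0=1+128\cot^2\vartheta$, and choose $\mu$ so that $\mu e^{1/T}=\frac12\tan\vartheta$ at $t=t_*$. On $[t_*,t^*]$ the function $1/T$ varies by $O(t_*)$. So there $\Psi'=\frac12\tan\vartheta+O(t_*)$, whereas $\Psi_0'=\tan\vartheta+O(t_*)$. For large $i_0$ we can therefore choose the constant of integration so that
$$\Psi_0<\Psi\ \text{ on }[t_*,s_2),\qquad\Psi_0>\Psi\ \text{ on }(s_2,t^*].\tag{14}$$
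Also $|d\psi|\ge\frac k8\tan\vartheta$ on $\{0<t\le t^*\}$.

In both cases $1+\lambda/|d\psi|^2\le\omega_0$. Fix $i_0$ so large that $|g_1-g_0|<\delta/2$ and $\mathrm{Ric}(g_1)\ge K'$ for some $K'>K$. Extend $g_1$ by $g_0$ outside the collar.

From now on constants may depend on these choices, but not on $k$. Gradients, divergence, volume and $\Delta$ refer to $g_1$. Distances and balls refer to $g_0$. The definitions give three facts for large $k$.

* For any $\gamma>0$, any fixed derivative of a tame quantity is at most $\tau^\gamma$, uniformly in the collar.
* $\tau$ varies by a factor $1+o(1)$ on $B(x,2\tau(x)^{-1/3})$, and $e^\psi$ does so on $B(x,\tau(x)^{-2})$.
* For fixed $k$ and every $C$, $\tau^Ce^\psi\to0$ as $t\to0$.

## 4. Local waves

**Lemma 3.** *Let $N$ be given and let $k$ be sufficiently large. For each point $q$ with $0<t(q)\le s_3$ and each unit covector $e$ at $q$, there is a real smooth function $w$, supported in $B(q,\tau(q)^{-1/3})$, such that*
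$$|e^{-\psi(q)}dw(q)-e|\le\tau^{-1/2},$$
$$|\partial^lw|\le\tau^{l+1}e^\psi,\qquad|\partial^l(\Delta+\lambda)w|\le\tau^{-N}e^\psi\qquad(l\le4).$$

*Proof.* Freeze $\tau=\tau(q)$. A quadratic change of coordinates gives $q=0$, $g_1(0)=I$ and $\partial g_1(0)=0$. Its coefficients, and all Taylor coefficients and remainders below, have tame bounds.

Put $\omega=1+\lambda/|d\psi(q)|^2$ and take $\xi$ from (11). Let
$$\alpha=\nabla T(q),\qquad\beta=\sqrt\omega\,|\alpha|\,\xi,\qquad\zeta=\alpha+i\beta .$$
Then $\zeta\cdot\zeta=-\lambda/\tau^2$ and $|\zeta|\asymp1$. Let $\mathcal H=\tau^{-1}\mathrm{Hess}\,\psi(q)=\mathrm{Hess}\,T-T^{-2}dT^2$. By (11),
$$\kappa_0:=\frac{\mathcal H(\nu,\nu)+\omega\mathcal H(\xi,\xi)}{1+\omega}\ge c>0.$$
The matrix $S=\mathcal H-\kappa_0I$ satisfies $S(\alpha,\alpha)+S(\beta,\beta)=0$. This is exactly the condition for a real symmetric matrix $S'$ to exist with $S'\beta=S\alpha$ and $S'\alpha=-S\beta$. Choose one with $|S'|\le C|S|$. Then $(S+iS')\zeta=0$.

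Consequently
$$\Phi=\psi(q)/\tau+\zeta\cdot x+\tfrac12(S+iS')(x,x)$$
satisfies $\langle d\Phi,d\Phi\rangle+\lambda/\tau^2=O(|x|^2)$, where the pairing is complex bilinear. The operator $\zeta\cdot\partial$ maps homogeneous polynomials of degree $j+1$ onto those of degree $j$, with a uniformly bounded right inverse. So for any $J$ we can add terms of degree at least $3$ to $\Phi$, one degree at a time, and obtain
$$\langle d\Phi,d\Phi\rangle+\lambda/\tau^2=O(|x|^{2J}).$$

Choose a complex linear form $\ell$ of bounded norm with $\operatorname{Re}\ell=e$ and $\ell(\zeta)=0$. This is possible because the second condition only prescribes $\operatorname{Im}\ell$ on the orthogonal vectors $\alpha,\beta$. The same induction gives polynomials $a_0=\ell+O(|x|^2)$ and $a_1,\dots,a_J$, all vanishing at $0$, with
$$2\langle d\Phi,da_j\rangle+(\Delta\Phi)a_j+\Delta a_{j-1}=O(|x|^{2J}),\qquad a_{-1}=0.$$
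For $\mathbf a=\sum\tau^{-j}a_j$ it follows that
$$e^{-\tau\Phi}(\Delta+\lambda)(\mathbf a\,e^{\tau\Phi})=O(\tau^2|x|^{2J}+\tau^{-J}),$$
with the corresponding bounds for derivatives.

For $|x|\le2\tau^{-1/3}$ and large $k$, the quadratic term dominates the Taylor remainder, so
$$\tau\operatorname{Re}\Phi-\psi\le-\tfrac c4\tau|x|^2.$$
Let $w$ be $\operatorname{Re}(\mathbf a\,e^{\tau\Phi})$ times a cutoff at scale $\tau^{-1/3}$. The cutoff errors carry a factor $e^{-c'\tau^{1/3}}$. Also $|x|^je^{-c\tau|x|^2/4}\le C_j\tau^{-j/2}$, and each derivative costs at most $\tau$ times a tame factor. Taking $J=N+10$ gives the claims. ∎

## 5. Proof of Theorems A and B

The integer $N$ is fixed at the end, and then $k$ is taken large. **Exponents denoted $C$, $C_0$, $D_0$ do not depend on $N$.** Call a quantity *small in $C^l$* if its derivatives up to order $l$ are bounded by $\tau^{C-N}e^\psi$.

### Step 1: superposition

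Choose a locally finite net in $\{0<t\le s_3\}$ with spacing comparable to $\tau^{-5}$. At each net point $q$ take the waves $w_{q,1},\dots,w_{q,n}$ for an orthonormal basis of covectors. Let $\chi_0(t)$ be a fixed cutoff, equal to $0$ for $t\le t_*$ and to $1$ for $t\ge s_1$. For coefficients $\gamma_{q,j}\in[-1,1]$ put
$$u_1=\chi_0u_0+\sum_{q,j}\gamma_{q,j}w_{q,j},\qquad f_1=(\Delta+\lambda)u_1 .$$
At most $O(\tau^{5n})$ waves meet any point. By (14), the error from $\chi_0$ is exponentially small in $k$ relative to $e^\psi$, and $\tau\asymp k$ on its support. Thus $f_1$ is small in $C^4$.

We also have
$$|\partial^lu_1|\le\tau^{C_0}\big(e^\psi+|du_1|\big)\qquad(l\le3,\ 0<t\le t^*).\tag{15}$$
Indeed, the derivatives of the sum of waves are at most $\tau^Ce^\psi$. For $t\le s_2$ the same holds for $\chi_0u_0$, by (14). For $t\ge s_2$, (13) gives $|\partial^lu_0|\lesssim k^l|du_0|\le k^l(|du_1|+\tau^Ce^\psi)$.

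In case B, (13) and (14) further give $|du_1|\ge e^\psi$ on $\{s_3\le t\le t^*\}$.

### Step 2: isolating the critical points

Put $D_0=n(C_0+1)+3$ and
$$\mathcal Z=\{0<t\le s_3:\ |du_1|\le\tau^{-D_0}e^\psi\}.$$
Take the coefficients independent and uniform in $[-1,1]$. Fix $x$, and condition on all coefficients except the $n$ belonging to a nearest net point. By Lemma 3, $e^{-\psi(x)}du_1(x)$ is an affine function of these $n$, with determinant at least $\frac12$ in absolute value. So $\mathbb P\big(|du_1(x)|\le se^{\psi(x)}\big)\le Cs^n$ for all $s>0$. By Fubini's theorem we can fix the coefficients so that
$$\int_{\{0<t\le s_3,\ |du_1|\le2\tau^{-D_0}e^\psi\}}\tau^{nD_0}\,d\mathrm{vol}\le C.\tag{16}$$

Put $\varrho=\tau^{-D_0-C_0-1}$. If $x\in\mathcal Z$, then (15) and Gronwall's inequality give $|du_1|\le2\tau^{-D_0}e^\psi$ on $B(x,\varrho(x))$.

Consider the shell $\{2^j\le\tau<2^{j+1}\}$, and put $\varrho_j=2^{-(j+1)(D_0+C_0+1)}$. By (16), a maximal $\varrho_j$-separated subset of the part of $\mathcal Z$ in this shell has $O(2^{jn(C_0+1)})$ points. The closed balls of radius $2\varrho_j$ about them cover the $\varrho_j$-neighbourhood of that part of $\mathcal Z$. Their radii have sum $O(2^{-3j})$.

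Take these balls for all $j$. Repeatedly replace two intersecting balls by a ball that contains both and has radius at most the sum of their radii. If $j$ is the least shell index among the constituents of a merged ball, then its radius is $O(2^{-3j})$. It therefore meets at most three shells and has finitely many constituents. So the process stabilizes locally.

We obtain a locally finite family of **disjoint** closed balls $B$, of radii $O(\tau^{-3})$, covering $\mathcal Z$. Each point of $\mathcal Z$ is at distance at least $c\varrho$ from the complement of its ball.

In each $B$ choose concentric balls $B''\Subset B'\Subset B$, with gaps comparable to $\varrho$, such that $\mathcal Z\cap B$ lies in the interior of $B''$. Cutoffs between these balls have derivatives of order at most $5$ bounded by $\tau^C$.

### Step 3: solving exactly near the critical points

On the ball concentric with $B$ of radius $\tau^{-2}$, solve $(\Delta+\lambda)z_B=-f_1$ with zero boundary values. After rescaling to the unit ball, the operator is a small perturbation of the Euclidean Laplacian. So the solution exists, and it is small in $C^5$ on $B$ by the Schauder estimates.

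Let $\kappa_B$ be a cutoff equal to $1$ on $B'$ and supported in $B$. Put
$$u=u_1+\sum_B\kappa_Bz_B,\qquad f=(\Delta+\lambda)u .$$
Then $u-u_1$ is small in $C^5$, $f$ is small in $C^3$, and $f=0$ on every $B'$.

For fixed $k$, each derivative of any order of the waves and of the $\kappa_Bz_B$ is bounded by a constant times a power of $\tau$ times $e^\psi$. Hence $u$ and $f$ extend smoothly by zero to $\overline\Omega$.

### Step 4: writing the error as a divergence

Write $d\mathrm{vol}=\mathcal J\,dt\,d\mathrm{vol}_\Sigma$ and set
$$\mathbf F=-\mathcal J^{-1}\Big(\int_0^tf\mathcal J\,ds\Big)\partial_t .$$
Then $\operatorname{div}\mathbf F=-f$. For $N>C$ the function $\tau^{C-N}e^\psi$ increases with $t$. So $\mathbf F$ is small in $C^3$.

In case B we also need $\mathbf F$ to vanish near $t=t^*$. On the connected shell $\mathcal S=\{s_4<t<t^*\}$ we have $u=u_0$, and we extend $u$ by $u_0$ to the rest of the tube. Then
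$$\lambda\int u=\int f=O\big(k^{C-N}e^{\psi(s_4)}\big).$$
Fix $\theta\in C_c^\infty(\mathcal S)$ with integral $1$. Replace $u$ by $u-(\int u)\theta$, and recompute $f$ and $\mathbf F$. Now $\int f=0$. All the smallness bounds persist, because $e^\psi\ge e^{\psi(s_4)}$ and $\tau\asymp k$ on $\mathcal S$.

Cut $\mathbf F$ off inside $\mathcal S$ by a fixed function of $t$. The resulting error $f+\operatorname{div}\mathbf F$ is supported in a fixed compact subset of $\mathcal S$. It has integral zero and $C^3$ norm $O(k^{C-N}e^{\psi(s_4)})$. By the Poincaré lemma with compact supports, it is the divergence of a field compactly supported in $\mathcal S$ with the same bound. Subtract that field from $\mathbf F$. Then $\operatorname{div}\mathbf F=-f$ on all of $\{t>0\}$.

In both cases we next make $\mathbf F$ vanish near $\mathcal Z$. On each $B'$ the form $\iota_{\mathbf F}\mathrm{vol}$ is closed. By the radial homotopy formula it equals $d\beta_B$, with $\beta_B$ small in $C^3$. Subtract $\sum_Bd(\kappa_B'\beta_B)$ from it, where $\kappa'_B$ equals $1$ on $B''$ and is supported in $B'$. The new field satisfies
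$$\operatorname{div}\mathbf F=-f,\qquad\mathbf F\text{ is small in }C^2,\qquad\mathbf F=0\text{ near }\mathcal Z.\tag{17}$$

### Step 5: correcting the metric

Work in $\{0<t<s_3\}$ in case A and in $\{0<t\le t^*\}$ in case B. Off $\mathcal Z$, for large $N$, we have $|du|\ge\frac12|du_1|\ge\frac12\tau^{-D_0}e^\psi$. By (15), also $|\partial^lu|\le\tau^C|du|$ there for $l\le3$. Put
$$\mathbf e=\nabla u/|\nabla u|,\qquad \mathbf y=\mathbf F/|\nabla u|.$$
Their derivatives up to order two are bounded by $\tau^C$ and $\tau^{C-N}$ respectively. Define the symmetric endomorphism
$$\mathcal A=I+\mathbf y\otimes\mathbf e+\mathbf e\otimes\mathbf y-\langle\mathbf y,\mathbf e\rangle\,\mathbf e\otimes\mathbf e+s\,(I-\mathbf e\otimes\mathbf e).$$
Here $s=s(\mathbf e,\mathbf y)$ is determined by $\det\mathcal A=1$ and $s(\mathbf e,0)=0$. It is smooth for small $\mathbf y$ by the implicit function theorem. By (17), $\mathcal A$ extends smoothly by $I$ across $\mathcal Z$.

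We have $\mathcal A\nabla u=\nabla u+\mathbf F$. The metric $g=g_1(\mathcal A^{-1}\cdot,\cdot)$ has the same volume form as $g_1$, so
$$\Delta_gu+\lambda u=\operatorname{div}(\nabla u+\mathbf F)+\lambda u=0 .$$
Now fix $N$ so large that
$$|\partial^l(g-g_1)|\le\tau^{-1}\qquad(l\le2).\tag{18}$$

In case A, multiply $g-g_1$ by a fixed cutoff equal to $1$ for $t\le s_2$ and to $0$ near $s_3$. Let $U=\overline\Omega\cup\{0<t<s_2\}$. In case B, we already have $g=g_0$ near $t=t^*$. In both cases extend $g$ by $g_0$ to the rest of $M$.

The metric $g$ is continuous, smooth off $\Sigma$, and within $\delta$ of $g_0$ for large $k$. The equation holds weakly across $\Sigma$, since $du$ vanishes to infinite order there.

On each component of $\{0<t<s_2\}$ the metric is smooth, and $u\not\equiv0$ because $du\ne0$ off $\mathcal Z$. By classical unique continuation [AKS], $u$ vanishes on no open subset of these components.

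### Step 6: $g$ is a $K$-limit

Let $\phi$ be a smooth cutoff equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. With $t_j=j^{-1/2}$, put
$$g^{(j)}=g_0+\sum_{i_0\le i<j}p_i+\phi(t/t_j)\,(g-g_1).$$
These metrics are smooth, equal $g_0$ on $\Omega$, and converge uniformly to $g$.

For $t\le t_j$ we have $g^{(j)}=g_0$. For $t\ge t_j$ the first two terms add up to $g_1$. By (18), $\mathrm{Ric}(g^{(j)})-\mathrm{Ric}(g_1)$ is there bounded by $Ct^{-C}\tau^{-1}$. This tends to zero as $k\to\infty$, uniformly in $j$ and in the point. Since $\mathrm{Ric}(g_1)\ge K'>K$, for large $k$ all the $g^{(j)}$ have $\mathrm{Ric}\ge K$. This proves Theorems A and B. ∎

## 6. Proof of Corollary C

It suffices to obtain $\mathrm{Ric}\ge K$ with $K<n-1$ arbitrarily close to $n-1$, and then rescale.

**Part 2.** Apply Theorem A on the round sphere, and let $g_j\to g$ be the smooth approximations. Choose a smooth domain $U'$ with $\overline\Omega\subset U'\Subset U$. Choose $x\in\Omega$ and $s>0$ with $d_g(x,\Sigma)=3s/2$ and $B_g(x,5s)\subset U'$.

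Let $u_j$ be the $g_j$-harmonic function on $U'$ with boundary values $u$. The energy estimate gives $u_j\to u$ in $H^1$. By the De Giorgi–Nash estimate the convergence is locally uniform. Dividing by $\sup_{U'}|u|$ gives the claim.

**Part 1.** Take $g,u,\lambda$ from Theorem B and a ball $B\Subset\Omega$. We first arrange that *every* $\lambda$-eigenfunction vanishes on $B$.

Consider the smooth changes of $g$, compactly supported in $B$, that keep $\mathrm{Ric}>K$ there and keep $|g-g_0|<\delta$. Each gives a $K$-limit having $u$ as a $\lambda$-eigenfunction. Choose one for which the $\lambda$-eigenspace $\mathcal E$ has least dimension, and call it $g$ again.

Let $h$ be a smooth trace-free symmetric endomorphism field, compactly supported in $B$. The metrics $g(e^{-\epsilon h}\cdot,\cdot)$ have the same volume form as $g$. For small $\epsilon$, minimality shows that their $\lambda$-eigenspaces $\mathcal E_\epsilon$ have dimension at least $\dim\mathcal E$. Along a sequence $\epsilon\to0$, orthonormal bases of $\mathcal E_\epsilon$ converge in $H^1$ to an orthonormal family in $\mathcal E$, which must be a basis.

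So each $w\in\mathcal E$ is a limit of functions $w_\epsilon\in\mathcal E_\epsilon$. The two weak equations give
$$\int\langle(e^{\epsilon h}-I)\nabla w_\epsilon,\nabla w\rangle=0,\qquad\text{and hence}\qquad\int\langle h\nabla w,\nabla w\rangle=0 .$$
As $h$ is arbitrary, $\nabla w=0$ on $B$. Since $\lambda>0$, this forces $w=0$ on $B$.

Now let $g_j\to g$ be smooth with $\mathrm{Ric}\ge K$. By min–max, $g_j$ has an eigenvalue $\lambda_j\to\lambda$. By the De Giorgi–Nash estimate, corresponding normalized eigenfunctions $u_j$ subconverge uniformly to some nonzero $w\in\mathcal E$. Take $x\in B$ and $s=\frac25d_g(x,\operatorname{supp}w)$. Then $\max_{B(x,2s)}|u_j|\to0$, while $\max_{B(x,3s)}|u_j|$ stays bounded below. ∎
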